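\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Dead}{Dead}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\Pf}{Pf}

\begin{document}

\title[Shortest Augmenting Paths in General Graphs]{Shortest Augmenting Paths in General Graphs\\ and in Linear Matroid Parity}
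\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Vertices of a graph ask, one at a time, to be matched, and each request is served along a shortest augmenting path. For $n$ requests on one side of a bipartite graph, the total length of these paths is known to be $O(n\log^2 n)$, and on trees it is $O(n\log n)$. We prove the bound $O(n\log^2 n)$ for all graphs. Thus the largest possible number of requests can be served with $O(\log^2 n)$ amortized changes, without any assumption of bipartiteness. The same bound holds for linear matroid parity over any field. It remains valid when an adversary replaces the matching before every request, and in this form it is tight. All these results follow from a theorem on the order of vanishing of the minors of a symbolic matrix whose coefficient matrices have rank at most two.
\end{abstract}

\maketitle

\section{Introduction}

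Of all the paths along which a matching can be augmented, a shortest one disturbs it least. This choice underlies the algorithms of Edmonds and Karp~\cite{EK72}, Hopcroft and Karp~\cite{HK73}, and Micali and Vazirani~\cite{MV80}. Their analyses use the freedom to take a path that is shortest in the whole graph. Much less is known when an adversary dictates where each path has to start. Bosek, Leniowski, Sankowski and Zych-Pawlewicz~\cite{BLSZ17} bounded the total length of $n$ such paths by $O(n\log n)$ on trees. Bernstein, Holm and Rotenberg~\cite{BHR19} bounded it by $O(n\log^2 n)$ on bipartite graphs. Both arguments rest on Hall's condition. For graphs with odd cycles we know of no earlier bound below the trivial $O(n^2)$. We prove the bound $O(n\log^2 n)$ for all graphs and, more generally, for linear matroid parity.

The model is as follows. Let $G=(V,E)$ be an arbitrary finite graph, not known in advance. In each turn one vertex \emph{requests} to be matched and reveals all its incident edges. The request is accepted if some matching covers this vertex together with all vertices accepted before. The vertex sets that can be covered by a matching are the independent sets of a matroid, so this rule serves at all times the largest possible number of requests. If every vertex makes a request, the final matching is a maximum matching of $G$. A rejected request changes nothing, and we count only the accepted ones. We denote them by $v_1,\dots,v_n$, where $n\geq2$, and put $T_t=\{v_1,\dots,v_t\}$.

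Let $M$ be a matching that covers $T_{t-1}$. Vertices not covered by $M$ are \emph{free}. If $v_t$ is free, an \emph{augmenting path} for $v_t$ is a simple $M$-alternating path that starts in $v_t$ and ends either in another free vertex or, with an edge of $M$, in a vertex outside $T_t$. Flipping it gives a matching that covers $T_t$. If $v_t$ is already covered, its augmenting path has length $0$. The Shortest Augmenting Path algorithm flips a shortest augmenting path for $v_t$ in turn $t$. Every unmatched edge on this path is incident to $T_t$, so it has been revealed. When $G$ is bipartite and only one side makes requests, this is exactly the model and the algorithm of~\cite{BLSZ17,BHR19}. We write $\|\pi\|$ for the number of edges of a path $\pi$, and we put $[n]=\{1,\dots,n\}$ and $J=\lfloor\log_2 n\rfloor+1$.

\section{Motivation and Related Work}

Grove, Kao, Krishnan and Vitter~\cite{GKKV95} introduced the bipartite model, in which arriving clients are assigned to servers and may later be reallocated. They showed that $\Omega(n\log n)$ reallocations can be necessary. Chaudhuri, Daskalakis, Kleinberg and Lin~\cite{CDKL09} proved that shortest augmenting paths achieve $O(n\log n)$ for a random order of arrivals, and conjectured the same for every order. The first subquadratic bound for all bipartite graphs and all orders was $O(n\sqrt n)$, obtained with a different algorithm~\cite{BLSZ14}. The conjecture was proved for trees in~\cite{BLSZ17}. The bound $O(n\log^2 n)$ of~\cite{BHR19} was extended by Buchbinder, Gupta, Hathcock, Karlin and Sarkar~\cite{BGHKS24} to the intersection of a partition matroid with an arbitrary matroid.

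The analyses in~\cite{BLSZ17,BHR19} still apply if an adversary replaces the matching before every turn. Balig\'acs, Bosek, Putra, Soko{\l}owski and Zych-Pawlewicz~\cite{BBPSZ26} call this the \emph{malicious} setting. They show that for infinitely many $n$ it requires $\Omega(n\log^2 n)$ changes, already on bipartite graphs. Our theorems hold in the malicious setting, so their bound on the total cost is tight. They do not decide the conjecture of~\cite{CDKL09}, which concerns only the matchings that the algorithm itself produces.

All this work separates those who ask from those who serve. Many pairing problems have no such separation. Think of machines that mirror each other's data: a machine may first be used as a partner and later need a partner of its own. Our model gives the algorithm the information that is guaranteed in fully online matching~\cite{HKT20}, where the graph is general and all neighbours of a vertex are known by its deadline. Some such guarantee is needed. If a vertex reveals only its edges to earlier vertices, a path growing at both ends forces $\Omega(n^2)$ changes to a maximum matching. The same example works for edge arrivals~\cite{BHR19}, and almost quadratic cost is unavoidable even when the edges arrive in random order~\cite{BD20}.

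Odd cycles are a real obstacle to the known proofs. The argument of~\cite{BHR19} grows the layers of an alternating search and compares their sizes by a strengthened Hall's condition. In a general graph an alternating walk need not contain an alternating path with the same ends, and a prefix of a shortest alternating path need not be shortest. Bounds on path lengths can also simply fail. For example, the bound $O(|V|/d)$ on a shortest augmenting path in $d$-regular bipartite graphs is false for general $d$-regular graphs~\cite{DHP26}.

Linear matroid parity is the classical common generalization of matching in general graphs and linear matroid intersection~\cite{Lov80}. Hamada and Iwata~\cite{HI26} recently extended to it Cunningham's analysis~\cite{Cun86} of shortest augmenting paths. That result concerns the offline problem, in which no adversary prescribes where a path starts.

Our proof borrows several ideas. Bounding the paths for the worst possible matching, and charging them to parts of the instance that die, follows~\cite{BLSZ17}. Counting the paths longer than $h$ separately for each $h$ follows~\cite{BHR19}, and our potential plays the role of their balanced flow. The symbolic matrix is due to Tutte~\cite{Tut47} and Lov\'asz~\cite{Lov79}. The degree of a space of rational vectors is classical~\cite{For75}, and our notion of stability is modelled on that of vector bundles~\cite{HN75}. The main new step is Lemma~\ref{lem:halve}, which replaces the growth of layers.

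\section{The order of vanishing}\label{sec:order}

The main result for graphs is the following.

\begin{theorem}\label{thm:graph}
Let $G$ be any graph in which some matching covers $T_n$. For each $t\in[n]$ let $M_{t-1}$ be an arbitrary matching that covers $T_{t-1}$, and let $\pi_t$ be a shortest augmenting path for $v_t$ with respect to $M_{t-1}$. Then for every $h\geq1$ at most $O(n\log n/h)$ of these paths are longer than $h$, and
\[
\sum_{t=1}^n\|\pi_t\|=O(n\log^2 n).
\]
\end{theorem}

We prove it in a more general form. Let $\F$ be any field, and let $E$ be a finite set of \emph{lines}. Each line $e$ is a pair of linearly independent vectors $a_e,b_e\in\F^N$.

\begin{definition}
A set $M\subseteq E$ is a \emph{matching} if its $2|M|$ vectors are linearly independent. It \emph{covers} a set of coordinates $T\subseteq[N]$ if the restrictions of these vectors to $T$ span $\F^T$.
\end{definition}

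A graph is the case where the coordinates are the vertices and $a_e,b_e$ are the unit vectors of the ends of the edge $e$. In general the requests $v_1,\dots,v_n$ are distinct coordinates. A line is revealed as soon as one of its vectors is nonzero in a requested coordinate. A cheapest way of serving a request never adds an unrevealed line, since such a line could be left out. So the following theorem also describes an online algorithm.

\begin{theorem}\label{thm:parity}
Suppose that some matching of lines covers $T_n$. For each $t\in[n]$ let $M_{t-1}$ be an arbitrary matching that covers $T_{t-1}$, and let $\ell_t$ be the minimum of $|M_{t-1}\mathbin{\triangle}M|$ over all matchings $M$ that cover $T_t$. Then for every $h\geq1$ at most $O(n\log n/h)$ turns have $\ell_t>h$, and $\sum_t\ell_t=O(n\log^2 n)$.
\end{theorem}

The constants are absolute. They do not depend on $\F$, $N$ or $|E|$. The theorem contains the bound of~\cite{BHR19} and, for linear matroids, the bound of~\cite{BGHKS24}. Two further consequences are derived in Appendix~\ref{app:order}. The first is about the classical offline method, and it uses augmenting paths in their usual sense.

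\begin{corollary}\label{cor:offline}
Start with the empty matching in an $n$-vertex graph. Repeatedly choose any free vertex from which there is an augmenting path, and flip a shortest augmenting path from that vertex. The total length of the flipped paths is $O(n\log^2 n)$.
\end{corollary}

\begin{corollary}\label{cor:degree}
Let every vertex of a graph have a positive integer capacity, and let each request raise the demand of one vertex by one, starting from zero. Suppose that after $n$ requests some subgraph has all its degrees between demand and capacity. Then such a subgraph can be maintained online with $O(n\log^2 n)$ edge changes in total.
\end{corollary}

We will not follow the paths themselves. A matching becomes a point, and the cost of a request is bounded by the order to which certain polynomials vanish at that point. Let $x=(x_e)_{e\in E}$ be indeterminates and let $\K=\F(x)$. We also need a second copy $x'$ of the indeterminates, and we put $\K'=\F(x,x')$. For $Y\subseteq E$ we denote by $f\mapsto f^Y$ the automorphism of $\K'$ that swaps $x_e$ with $x'_e$ for all $e\in Y$. All tensor products are over $\F$, and all degrees are total degrees.

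\begin{definition}
Fix a point $\chi\in\F^E$. The \emph{order} $\ord f$ of a nonzero polynomial $f$ is the least degree of a monomial in its expansion in the variables $x_e-\chi_e$ and $x'_e-\chi_e$. We put $\ord 0=\infty$ and $\ord(f/g)=\ord f-\ord g$. If $U$ is a finite-dimensional $\F$-space, the order of a vector in $\K'\otimes U$ is the least order of its coordinates in an $\F$-basis of $U$.
\end{definition}

The following facts are immediate, and we use them without comment.

\begin{observation}
We have $\ord(fg)=\ord f+\ord g$ and $\ord(f+g)\geq\min\{\ord f,\ord g\}$. A nonzero polynomial satisfies $0\leq\ord f\leq\deg f$. Swaps preserve the order. Substituting $\chi_e$ for $x_e$ in a polynomial does not decrease it. An $\F$-linear map does not decrease the order of a vector, so this order is independent of the basis.
\end{observation}

Consider the skew-symmetric $N\times N$ matrix
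\[
W=\sum_{e\in E}x_e\,(a_eb_e^{\top}-b_ea_e^{\top}),
\]
and let $\chi_M\in\{0,1\}^E$ be the indicator vector of a matching $M$.

\begin{lemma}\label{lem:reduce}
Let $M$ be a matching and let $T\subseteq[N]$.
\begin{enumerate}
\item If $M$ covers $T$, then the rows $T$ of $W(\chi_M)$ are linearly independent.
\item If some $|T|\times|T|$ minor in the rows $T$ of $W$ has finite order $\mu$ at $\chi_M$, then some matching $M'$ covers $T$ and satisfies $|M\mathbin{\triangle}M'|\leq2\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
The proof is in Appendix~\ref{app:order}.
\end{proof}

This reduces our task to a statement about matrices. Skew-symmetry plays no further role.

\begin{theorem}\label{thm:matrix}
Let $A=\sum_{e\in E}x_eA_e$, where each $A_e\in\F^{n\times N}$ has rank at most two, and let the rows of $A$ be linearly independent over $\K$. For each $t\in[n]$ choose a point of $\F^E$ at which the first $t-1$ rows are linearly independent. Let $\mu_t$ be the least order, at this point, of a $t\times t$ minor in the first $t$ rows. Then for every integer $k\geq1$ at most $2n/(k+1)$ indices $t$ satisfy $\mu_t\geq35kJ$.
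\end{theorem}

\section{Dead forms}\label{sec:dead}

From now on we fix $A$ and $k$ as in Theorem~\ref{thm:matrix}. In this section we define a potential that does not depend on the chosen points, and hence not on the matchings.

Row vectors of length $N$ are called \emph{forms}. They act on column vectors $z\in\K^N$. A form is \emph{constant} if its entries lie in $\F$. Let $\rho_1,\dots,\rho_n$ be the rows of $A$, and let $Z_t\subseteq\K^N$ be the common kernel of $\rho_1,\dots,\rho_t$, with $Z_0=\K^N$. Let $L_e\subseteq\F^N$ be the row space of $A_e$, so that $\dim L_e\leq2$. We keep calling the elements of $E$ lines.

\begin{definition}
A form is \emph{simple} if it equals $s_0+\sum_ex_es_e$ with $s_0\in\F^N$ and $s_e\in L_e$. The simple forms make up a finite-dimensional $\F$-space $\cS$. A \emph{section} is a subspace $H\subseteq\K^N$ that is the common kernel of a set of simple forms. A simple form is \emph{dead} on $H$ if it vanishes on $H$. We write $\Dead(H)$ for the $\F$-space of dead forms, and $c(H)$ for the dimension of its subspace of constant forms.
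\end{definition}

The rows of $A$ are simple, so each $Z_t$ is a section. To \emph{cut} a section $H$ by a simple form $s$ is to replace it with $H\cap\ker s$. In a bipartite graph, the coordinate of a server is dead on $Z_t$ exactly when every matching of the first $t$ clients uses that server. These are the places where Hall's condition is tight, as with the dead vertices of~\cite{BLSZ17}. By cutting further we will also kill regions that are only nearly tight. The next definition measures how much is still alive.

\begin{definition}
Let $H\subseteq\K^N$ be a subspace of dimension $m$. The exterior product of a basis of $H$ is a vector in $\bigwedge^m\K^N$, whose coordinates are the $m\times m$ minors of that basis. Scale it so that its coordinates are polynomials without a common factor. The result is the \emph{Pl\"ucker vector} of $H$, and it is unique up to a factor from $\F$. The \emph{degree} $\deg H$ is the largest degree of its coordinates.
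\end{definition}

For instance $\K^N$ and $\{0\}$ have degree $0$. The degree lost in passing to a subspace is controlled by a determinant.

\begin{lemma}\label{lem:det}
Let $H'\subseteq H$ be subspaces of $\K^N$ with $\dim H-\dim H'=j$. There are $u_1,\dots,u_j\in H$ with the following property. If forms $s_1,\dots,s_j$ have entries in $\F[x]$ and vanish on $H'$, then
\[
D(s_1,\dots,s_j):=\det\big(s_i(u_{i'})\big)_{i,i'\in[j]}
\]
is a polynomial. If they are also linearly independent on $H$, then this polynomial is nonzero and has degree at most $\deg H-\deg H'+\sum_i\deg s_i$.
\end{lemma}

\begin{proof}
The proof is in Appendix~\ref{app:dead}.
\end{proof}

\begin{definition}
The \emph{weight} and the \emph{potential} of a section $H$ are
\[
\wt(H)=\deg H-c(H),\qquad \Phi(H)=\wt(H)+k\cdot\codim H .
\]
We call $H$ \emph{stable} if no section contained in it has smaller potential. Equivalently,
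\begin{equation}\label{eq:stable}
\wt(H)-\wt(H')\leq k\,(\dim H-\dim H')\qquad\text{for all sections }H'\subseteq H .
\end{equation}
\end{definition}

Lemma~\ref{lem:det} with $j=1$ shows that a cut by $s$ raises the degree by at most $\deg s$. A cut never lowers $c(H)$. Also $c(H)\leq\codim H$, because constant forms that are independent over $\F$ are independent over $\K$. This gives the following.

\begin{observation}\label{obs:cut}
A cut raises the weight by at most one, and a cut by a constant form does not raise it. Every section satisfies $\Phi(H)\geq(k-1)\codim H$.
\end{observation}

\begin{lemma}\label{lem:count}
For $t=0,\dots,n$ let $H_t$ have the least potential among the sections contained in $Z_t$. Then each $H_t$ is stable, and $\rho_t$ is dead on $H_{t-1}$ for at most $2n/(k+1)$ indices $t$.
\end{lemma}

\begin{proof}
Potentials are nonnegative integers, so $H_t$ exists, and it is clearly stable. The section $H_{t-1}\cap\ker\rho_t$ lies in $Z_t$. Hence $\Phi(H_t)\leq\Phi(H_{t-1})+k+1$, and $\Phi(H_t)\leq\Phi(H_{t-1})$ if $\rho_t$ is dead on $H_{t-1}$. Suppose that the latter happens $m$ times. Since $\Phi(H_0)\leq\Phi(\K^N)=0$ and $\codim H_n\geq n$, we get
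\[
(k-1)n\leq\Phi(H_n)\leq(k+1)(n-m).
\]
Thus $m\leq2n/(k+1)$.
\end{proof}

The last notion of this section takes the place of blossoms.

\begin{definition}\label{def:parallel}
For $C\subseteq E$ let $L_C=\sum_{e\in C}L_e$. The set $C$ is \emph{parallel} on a section $H$ if the restrictions to $H$ of the forms in $L_C$ span a $\K$-space of dimension one. In this case there is a nonzero $\K$-linear function $\alpha$ on $H$ such that
\[
\varphi(z)=p(\varphi)\,\alpha(z)\qquad\text{for all }\varphi\in L_C\text{ and }z\in H .
\]
We scale $\alpha$ so that the values $p(\varphi)$ are polynomials without a common factor. The $\F$-linear map $p\colon L_C\to\F[x]$ is the \emph{profile} of $C$. We let $\deg p$ be the largest degree of its values, and we put $\size(C)=\deg p+\dim_{\F}p(L_C)$.
\end{definition}

A parallel set can be killed by one cut, which is profitable when the set is large. Its profile depends only on lines that cannot be killed without killing the set.

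\begin{lemma}\label{lem:parallel}
Let $C$ be parallel on a section $H$, with $\alpha$ and $p$ as above.
\begin{enumerate}
\item Cutting $H$ by any $\varphi\in L_C$ with $p(\varphi)\neq0$ lowers the weight by at least $\size(C)$.
\item Let $f$ be a line, and suppose that all forms of $L_f$ vanish at some $z\in H$ with $\alpha(z)\neq0$. Then no value of $p$ involves $x_f$.
\end{enumerate}
\end{lemma}

\begin{proof}
The proof is in Appendix~\ref{app:dead}.
\end{proof}

\section{The proof}\label{sec:proof}

By Lemma~\ref{lem:count}, it remains to show that the row of an expensive turn is already dead.

\begin{lemma}\label{lem:key}
If $H\subseteq Z_{t-1}$ is a stable section and $\mu_t\geq35kJ$, then $\rho_t$ is dead on $H$.
\end{lemma}

We first describe the plan informally for a bipartite graph. If the new client is far from every free server, then it is separated from them by a set of servers that all lie deep in the alternating search. Think of the width of such a separator as the number of disjoint alternating paths that lead from it to free servers. Consider a second separator that is $\Delta$ steps closer to the client. Each of its disjoint paths uses $\Delta$ vertices before it reaches the first separator. Stability says that a separator of width $d$ encloses only $O(kd)$ living vertices. So if $\Delta$ is a large multiple of $k$, the second separator has at most half the width of the first. After $J$ such moves the width is zero.

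In a general graph the vertices close to the request need not have small width. A vertex in a blossom may have a short way out through the stem, which a path from the request cannot use because it came in that way. We will therefore leave small blossoms alive and pay only for the large ones.

We now make this precise. Fix $t$ and $H$ as in Lemma~\ref{lem:key}, and put
\[
h=35kJ,\qquad \Delta=11k .
\]
All orders are taken at the point $\chi$ chosen for $t$. Until Lemma~\ref{lem:key} is proved, $A$ and $A_e$ denote only the first $t$ rows of these matrices. The spaces $L_e$ are unchanged.

The next lemma supplies a vector $\kappa$ that plays the role of the alternating search.

\begin{lemma}\label{lem:kappa}
\leavevmode
\begin{enumerate}
\item If $\lambda\in\K^t$ and $\lambda_t=0$, then $\ord(\lambda A)=\ord\lambda$.
\item There is $\kappa\in\F[x]^t$ with $\kappa_t=1$, $\deg\kappa\leq h-1$ and $\ord(\kappa A)\geq h$.
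\end{enumerate}
\end{lemma}

\begin{proof}
The proof is in Appendix~\ref{app:proof}.
\end{proof}

A \emph{combination} is an element of $\K\otimes\cS$, that is, a formal sum of simple forms with coefficients in $\K$. Equivalently it is a tuple $\sigma=(\sigma_0,(\sigma_e)_{e\in E})$ with $\sigma_0\in\K^N$ and $\sigma_e\in\K\otimes L_e$. Its \emph{value} is the form
\[
\val\sigma=\sigma_0+\sum_ex_e\sigma_e ,
\]
and $\ord(\val\sigma)\geq\ord\sigma$. Different combinations may have the same value. Those of value zero are exactly the combinations
\[
\omega(m)=\Big(-\sum_ex_em_e,\ (m_e)_{e\in E}\Big),\qquad m_e\in\K\otimes L_e ,
\]
and $\ord\omega(m)=\min_e\ord m_e$. We use the same notation for coefficients in $\K'$. A swap acts on a combination through its coefficients, so $\sigma^Y=(\sigma_0^Y,(\sigma_e^Y)_{e\in E})$.

The algebraic version of a separator is as follows.

\begin{definition}
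A \emph{certificate of depth $r$ and width $d$} is a combination $\sigma\in\K\otimes\cS$ such that
\begin{enumerate}
\item $\val\sigma$ agrees with $\rho_t$ on $Z_{t-1}$,
\item $\ord\sigma\geq r$, and
\item $\sigma\in\K\otimes\Dead(H')$ for some section $H'\subseteq H$ with $\dim H-\dim H'\leq d$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:start}
There is a certificate of depth $h-1$ and width $n$.
\end{lemma}

\begin{proof}
The vector $\kappa A$ has degree at most $h$ and order at least $h$. So it equals its homogeneous part of degree $h$ in $x-\chi$. This part is $\kappa^\circ(A-A(\chi))$, where $\kappa^\circ$ is the homogeneous part of $\kappa$ of degree $h-1$. The forms $\rho_i-\rho_i(\chi)$ are simple, and we take
\[
\sigma=\sum_{i=1}^t\kappa^\circ_i\otimes\big(\rho_i-\rho_i(\chi)\big).
\]
Its value is $\kappa A$, which agrees with $\rho_t$ on $Z_{t-1}$ because $\kappa_t=1$. Its order is at least $h-1$. For $H'$ we cut $H$ by these $t\leq n$ forms.
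\end{proof}

\begin{lemma}\label{lem:halve}
Let $r$ be an integer with $3\Delta<r\leq h$. If there is a certificate of depth $r$ and width $d$, then there is one of depth $r-3\Delta$ and width $d/2$.
\end{lemma}

We prove this through four claims. Let $\sigma$ be the given certificate and let $H'$ be its section. Since $\val\sigma-\rho_t$ vanishes on $Z_{t-1}$, we have $\val\sigma=\lambda A$ for some $\lambda\in\K^t$ with $\lambda_t=1$. Therefore
\begin{equation}\label{eq:omega}
\sum_{i=1}^t\lambda_i\otimes\rho_i-\sigma=\omega(l),\qquad\text{where } l_e=\lambda A_e-\sigma_e .
\end{equation}
Call a line $e$ \emph{near} if $\ord l_e<r-\Delta$, and \emph{far} otherwise. The first claim says that the far lines have little influence on $l$.

\begin{claim}\label{clm:far}
There are $\bar l_e\in\F[x]\otimes L_e$, for $e\in E$, that do not involve the variables of far lines and satisfy $\ord(l_e-\bar l_e)\geq r-\Delta$.
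\end{claim}

\begin{proof}
The proof is in Appendix~\ref{app:proof}.
\end{proof}

The second claim connects the near lines with the separator. It replaces the statement that every path from a near vertex to the separator is long.

\begin{claim}\label{clm:swap}
For every $Y\subseteq E$ the combination $\sigma-\sigma^Y$ lies in $\K'\otimes\Dead(H')$, has order at least $r$, and satisfies
\[
\val(\sigma-\sigma^Y)=\sum_{e\in Y}(x_e-x'_e)\,l_e^Y\qquad\text{on }Z_{t-1}.
\]
\end{claim}

\begin{proof}
The first two statements hold because a swap changes only the coefficients and preserves their orders. For the third, apply the swap to~\eqref{eq:omega} and then take values. The right side gives
\[
-\sum_ex_e^Yl_e^Y+\sum_ex_el_e^Y=\sum_{e\in Y}(x_e-x'_e)\,l_e^Y .
\]
The left side gives $\sum_i\lambda_i^Y\rho_i-\val(\sigma^Y)$. On $Z_{t-1}$ the first term equals $\rho_t$, which equals $\val\sigma$.
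\end{proof}

We now construct the section of the new certificate. We start with $H$ and cut it repeatedly by constant forms, each time lowering the dimension by one. A cut of the current section by $s$ is \emph{deep} if $s$ agrees on this section with $\val\tau$ for some $\tau\in\K'\otimes\Dead(H')$ with $\ord\tau\geq\Delta$. A cut is \emph{heavy} if it lowers the weight by at least $\Delta$.

The \emph{rank} of a line $e$ is the dimension of the $\K$-space spanned by the restrictions of the forms in $L_e$ to the current section. It is $0$, $1$ or $2$. We divide the near lines of rank one into \emph{classes}, putting two lines together if they span the same space. Each class $C$ is parallel on the current section. If $p$ is its profile and $m=\sum_ic_i\varphi_i$ with $c_i\in\K'$ and $\varphi_i\in L_C$, we write $\langle m,p\rangle=\sum_ic_i\,p(\varphi_i)$. We put
\[
\theta_C=\sum_{e\in C}(x_e-x'_e)\,\langle l_e^C,p\rangle\in\K'.
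\]
We apply the following rules, in any order, for as long as one of them applies. Ranks, classes and profiles are recomputed after each application.

\begin{enumerate}
\item[(R1)] \emph{A near line $e$ has rank two.} Write $l_e^{\{e\}}=c_1\varphi_1+c_2\varphi_2$ in a basis $\varphi_1,\varphi_2$ of $L_e$, numbered so that $\ord c_2=\ord l_e\leq r-\Delta-1$. Cut by $\varphi_1$ and then by $\varphi_2$. The second cut is deep. Indeed, after the first cut Claim~\ref{clm:swap} gives $\varphi_2=\val\tau$ on the current section, where
\[
\tau=\frac{\sigma-\sigma^{\{e\}}}{(x_e-x'_e)\,c_2},\qquad \ord\tau\geq r-1-(r-\Delta-1)=\Delta .
\]
\item[(R2)] \emph{A class $C$ has $\ord\theta_C<r-\Delta$.} Cut by some $\varphi\in L_C$ with $p(\varphi)\neq0$. This cut is deep. Indeed, Claim~\ref{clm:swap} gives $\val(\sigma-\sigma^C)=\theta_C\,\alpha$ on the current section. So $\varphi=\val\tau$ there, where $\tau=p(\varphi)\,\theta_C^{-1}(\sigma-\sigma^C)$ has order at least $\Delta$.
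\item[(R3)] \emph{A class $C$ has $\size(C)\geq\Delta$.} Cut by some $\varphi\in L_C$ with $p(\varphi)\neq0$. This cut is heavy by Lemma~\ref{lem:parallel}(1).
\end{enumerate}

The process stops because the dimension decreases. Let $H^*$ be the final section. Let $s_1,\dots,s_j$ be the forms by which we have cut, in order, so that $j=\dim H-\dim H^*$.

\begin{claim}\label{clm:few}
We have $j\leq d/2$.
\end{claim}

\begin{proof}
Let $j_1$ be the number of applications of (R1) and (R2), and let $j_2$ be the number of applications of (R3). Then $j\leq2j_1+j_2$.

No cut by a constant form raises the weight, and there are at least $j_2$ heavy cuts. By~\eqref{eq:stable},
\begin{equation}\label{eq:heavy}
\Delta j_2\leq\wt(H)-\wt(H^*)\leq kj .
\end{equation}

To count the deep cuts, let $H''=H^*\cap H'$ and $d'=\dim H^*-\dim H''\leq d$. Choose forms $s_{j+1},\dots,s_{j+d'}\in\Dead(H')$ that cut $H^*$ down to $H''$. The forms $s_1,\dots,s_{j+d'}$ are independent on $H$ and vanish on $H''$. The first $j$ are constant and the others have degree at most one. Apply Lemma~\ref{lem:det} to $H''\subseteq H$. Then $D_0=D(s_1,\dots,s_{j+d'})$ is a nonzero polynomial, and
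\[
\deg D_0\leq\deg H-\deg H''+d'\leq\wt(H)-\wt(H'')+d'\leq k(j+d)+d\leq kj+2kd .
\]
Here we used $c(H'')\geq c(H)$ and~\eqref{eq:stable}.

Suppose that the cut by $s_i$ is deep, with combination $\tau_i$. Then $s_i-\val\tau_i$ vanishes on $H\cap\ker s_1\cap\dots\cap\ker s_{i-1}$. So on $H$ it is a $\K'$-linear combination of $s_1,\dots,s_{i-1}$. Replacing every such $s_i$ by $\val\tau_i$ is therefore a unitriangular row operation, which does not change the determinant. Now expand each $\tau_i$ in an $\F$-basis of $\Dead(H')$ and use multilinearity. Every term is a product of one coefficient of order at least $\Delta$ for each deep cut, and of a value of $D$ on simple forms that vanish on $H''$. That value is a polynomial by Lemma~\ref{lem:det}. Hence
\begin{equation}\label{eq:deep}
\Delta j_1\leq\ord D_0\leq\deg D_0\leq kj+2kd .
\end{equation}
Together, \eqref{eq:heavy} and~\eqref{eq:deep} give $11kj=\Delta j\leq3kj+4kd$, that is, $j\leq d/2$.
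\end{proof}

The classes that survive are small, and each has $\theta_C$ of high order. We show that the part of $\omega(l)$ on such a class is close to a combination of dead forms. A tuple indexed by $C$ is extended by zeros to all of $E$.

\begin{claim}\label{clm:close}
For every class $C$ of $H^*$ there is a tuple $m=(m_e)_{e\in C}$, with $m_e\in\K\otimes L_e$, such that $\omega(m)\in\K\otimes\Dead(H^*)$ and $\ord(m_e-l_e)\geq r-3\Delta$ for all $e\in C$.
\end{claim}

\begin{proof}
Let $p$ be the profile of $C$, and let $p'=p^E$ be the same map with all variables primed. Put $q=\dim_\F p(L_C)$. Since (R3) does not apply, $\deg p+q<\Delta$. Let $Q$ be the $\F$-space of polynomials in $x'$ of degree at most $\Delta$. Define a $\K$-linear map
\[
\Theta\colon\bigoplus_{e\in C}\K\otimes L_e\to\K\otimes Q,\qquad
\Theta(m)=\sum_{e\in C}(x'_e-x_e)\,\langle m_e,p'\rangle .
\]

\emph{Step 1: if $\Theta(m)=0$, then $\omega(m)\in\K\otimes\Dead(H^*)$.}
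Consider the simple forms $s=s_0+\sum_{e\in C}x_es_e$ with $s_0\in L_C$. On $H^*$ such a form equals $\big(p(s_0)+\sum_ex_e\,p(s_e)\big)\alpha$. So it is dead exactly when it lies in the kernel of the $\F$-linear map
\[
\varepsilon(s)=p'(s_0)+\sum_{e\in C}x'_e\,p'(s_e)\in Q .
\]
The $\K$-linear extension of $\varepsilon$ has kernel $\K\otimes\ker\varepsilon$, and it maps $\omega(m)$ to $\Theta(m)$.

\emph{Step 2: the tuple $\bar l_C=(\bar l_e)_{e\in C}$ almost lies in the kernel of $\Theta$.}
Let $f\notin C$ be a near line. Since (R1) does not apply, $f$ has rank zero or belongs to another class. In both cases all forms of $L_f$ vanish at some $z\in H^*$ with $\alpha(z)\neq0$. By Lemma~\ref{lem:parallel}(2), $p$ involves only the variables of $C$ and of far lines.

Since (R2) does not apply, the element
\[
(\theta_C)^C=\sum_{e\in C}(x'_e-x_e)\,\langle l_e,p^C\rangle
\]
has order at least $r-\Delta$. By Claim~\ref{clm:far} this remains true when each $l_e$ is replaced by $\bar l_e$. After this replacement, swap the variables of all far lines. This fixes $\bar l_e$ and turns $p^C$ into $p'$. Hence the polynomial $\Theta(\bar l_C)\in\F[x,x']$ has order at least $r-\Delta$. Its degree in $x'$ is at most $\Delta$. So, when it is expanded in monomials in $x'-\chi$, each coefficient has order at least $r-2\Delta$. The same bound then holds for its coordinates in every $\F$-basis of $Q$.

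\emph{Step 3: correction.}
Choose an $\F$-basis of $Q$ whose first $q$ elements span $p'(L_C)$, and choose an $\F$-basis of each $L_e$. The map $\Theta$ sends a basis vector $\varphi\in L_e$ to $x'_e\,p'(\varphi)-x_e\,p'(\varphi)$. So the matrix of $\Theta$ has entries of degree at most one in $x$ in its first $q$ rows, and entries from $\F$ in all other rows. Every nonzero minor of this matrix has degree at most $q$, and hence order at most $q$.

Take a nonsingular square submatrix of the largest possible size. The columns of $\Theta$ that meet it span the image of $\Theta$. So there is a vector $\delta$, supported on these columns, with $\Theta(\delta)=\Theta(\bar l_C)$. Cramer's rule for the submatrix and Step~2 give
\[
\ord\delta\geq r-2\Delta-q\geq r-3\Delta .
\]
By Step~1 and Claim~\ref{clm:far}, the tuple $m=\bar l_C-\delta$ has both required properties.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:halve}]
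Define a tuple $l^*$ as follows. On each class of $H^*$ it is the tuple from Claim~\ref{clm:close}. If $e$ is far, then $l^*_e=0$. The remaining lines are near and have rank zero on $H^*$, and for them $l^*_e=l_e$. For such a line both $L_e$ and $x_eL_e$ are contained in $\Dead(H^*)$. Therefore
\[
\omega(l^*)\in\K\otimes\Dead(H^*)\qquad\text{and}\qquad\ord\big(\omega(l)-\omega(l^*)\big)\geq r-3\Delta .
\]
Using~\eqref{eq:omega}, put
\[
\sigma^*=\sigma+\omega(l)-\omega(l^*)=\sum_{i=1}^t\lambda_i\otimes\rho_i-\omega(l^*).
\]
The first expression shows that $\val\sigma^*=\val\sigma$ and $\ord\sigma^*\geq r-3\Delta>0$.

The rows $\rho_1,\dots,\rho_{t-1}$ are dead on $H^*$. So the second expression shows that $\sigma^*$ and $1\otimes\rho_t$ have the same image in $\K\otimes(\cS/\Dead(H^*))$. This image has positive order and its coordinates lie in $\F$. Hence it is zero, and $\sigma^*\in\K\otimes\Dead(H^*)$. By Claim~\ref{clm:few}, $\sigma^*$ is a certificate of depth $r-3\Delta$ and width $d/2$.
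\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Start with the certificate of Lemma~\ref{lem:start} and apply Lemma~\ref{lem:halve} $J$ times. This is possible because $h-1>33kJ=3\Delta J$. We obtain a certificate $\sigma$ of width $n/2^J<1$. Thus $\sigma\in\K\otimes\Dead(H)$, and $\rho_t=\val\sigma=0$ on $H$.
\end{proof}

The three theorems now follow.

\begin{proof}[Proof of Theorems~\ref{thm:graph}, \ref{thm:parity} and~\ref{thm:matrix}]
Theorem~\ref{thm:matrix} follows from Lemma~\ref{lem:count} and from Lemma~\ref{lem:key} applied to $H=H_{t-1}$.

For Theorem~\ref{thm:parity}, let $A$ consist of the rows $v_1,\dots,v_n$ of $W$, and choose the point $\chi_{M_{t-1}}$ for $t$. The assumptions of Theorem~\ref{thm:matrix} hold by Lemma~\ref{lem:reduce}(1), applied to each $M_{t-1}$ and to a matching that covers $T_n$. By Lemma~\ref{lem:reduce}(2) we have $\ell_t\leq2\mu_t$. A nonzero $t\times t$ minor has degree at most $t$, so $\ell_t\leq2n$.

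Let $h\geq1$ be arbitrary and put $k=\lfloor h/(70J)\rfloor$. If $\ell_t>h$, then $\mu_t\geq35kJ$. So the number of such turns is at most $2n/(k+1)\leq140\,nJ/h$, where the case $k=0$ is trivial. Consequently
\[
\sum_{t=1}^n\ell_t=\sum_{h=0}^{2n-1}\big|\{t:\ell_t>h\}\big|\leq n+\sum_{h=1}^{2n-1}\frac{140\,nJ}{h}=O(n\log^2 n).
\]

For Theorem~\ref{thm:graph} it is enough to show that $\|\pi_t\|\leq\ell_t$. Suppose that $v_t$ is free, and let $M$ be any matching that covers $T_t$. The component of $M_{t-1}\mathbin{\triangle}M$ that contains $v_t$ is an alternating path starting in $v_t$. If its last edge belongs to $M$, it ends in a free vertex. Otherwise it ends, with an edge of $M_{t-1}$, in a vertex not covered by $M$, and this vertex lies outside $T_t$. In both cases it is an augmenting path for $v_t$.
\end{proof}

\begin{thebibliography}{BGHKS24}

\bibitem[BBPSZ26]{BBPSZ26}
J.~Balig\'acs, B.~Bosek, P.~Putra, M.~Soko{\l}owski, and A.~Zych-Pawlewicz.
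A tight lower bound for malicious online bipartite matching with limited recourse budget.
arXiv:2608.22524, 2026.

\bibitem[BD20]{BD20}
A.~Bernstein and A.~Dudeja.
Online matching with recourse: random edge arrivals.
In \emph{FSTTCS}, 2020.

\bibitem[BGHKS24]{BGHKS24}
N.~Buchbinder, A.~Gupta, D.~Hathcock, A.~R. Karlin, and S.~Sarkar.
Maintaining matroid intersections online.
In \emph{SODA}, 2024.

\bibitem[BHR19]{BHR19}
A.~Bernstein, J.~Holm, and E.~Rotenberg.
Online bipartite matching with amortized $O(\log^2 n)$ replacements.
\emph{J. ACM}, 66(5), 2019.

\bibitem[BLSZ14]{BLSZ14}
B.~Bosek, D.~Leniowski, P.~Sankowski, and A.~Zych.
Online bipartite matching in offline time.
In \emph{FOCS}, 2014.

\bibitem[BLSZ17]{BLSZ17}
B.~Bosek, D.~Leniowski, P.~Sankowski, and A.~Zych-Pawlewicz.
A tight bound for shortest augmenting paths on trees.
arXiv:1704.02093, 2017.

\bibitem[CDKL09]{CDKL09}
K.~Chaudhuri, C.~Daskalakis, R.~D. Kleinberg, and H.~Lin.
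Online bipartite perfect matching with augmentations.
In \emph{INFOCOM}, 2009.

\bibitem[Cun86]{Cun86}
W.~H. Cunningham.
Improved bounds for matroid partition and intersection algorithms.
\emph{SIAM J. Comput.}, 15(4), 1986.

\bibitem[DHP26]{DHP26}
V.~Dani, T.~P. Hayes, and S.~Pettie.
Maximum matching on regular nonbipartite graphs.
arXiv:2609.14126, 2026.

\bibitem[EK72]{EK72}
J.~Edmonds and R.~M. Karp.
Theoretical improvements in algorithmic efficiency for network flow problems.
\emph{J. ACM}, 19(2), 1972.

\bibitem[For75]{For75}
G.~D. Forney.
Minimal bases of rational vector spaces, with applications to multivariable linear systems.
\emph{SIAM J. Control}, 13(3), 1975.

\bibitem[GKKV95]{GKKV95}
E.~F. Grove, M.-Y. Kao, P.~Krishnan, and J.~S. Vitter.
Online perfect matching and mobile computing.
In \emph{WADS}, 1995.

\bibitem[HI26]{HI26}
K.~Hamada and S.~Iwata.
A shortest augmenting path algorithm for linear matroid parity.
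arXiv:2610.03030, 2026.

\bibitem[HK73]{HK73}
J.~E. Hopcroft and R.~M. Karp.
An $n^{5/2}$ algorithm for maximum matchings in bipartite graphs.
\emph{SIAM J. Comput.}, 2(4), 1973.

\bibitem[HKT$^+$20]{HKT20}
Z.~Huang, N.~Kang, Z.~G. Tang, X.~Wu, Y.~Zhang, and X.~Zhu.
Fully online matching.
\emph{J. ACM}, 67(3), 2020.

\bibitem[HN75]{HN75}
G.~Harder and M.~S. Narasimhan.
On the cohomology groups of moduli spaces of vector bundles on curves.
\emph{Math. Ann.}, 212, 1975.

\bibitem[Lov79]{Lov79}
L.~Lov\'asz.
On determinants, matchings, and random algorithms.
In \emph{FCT}, 1979.

\bibitem[Lov80]{Lov80}
L.~Lov\'asz.
Matroid matching and some applications.
\emph{J. Combin. Theory Ser. B}, 28(2), 1980.

\bibitem[MV80]{MV80}
S.~Micali and V.~V. Vazirani.
An $O(\sqrt{|V|}\,|E|)$ algorithm for finding maximum matching in general graphs.
In \emph{FOCS}, 1980.

\bibitem[Tut47]{Tut47}
W.~T. Tutte.
The factorization of linear graphs.
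\emph{J. London Math. Soc.}, 22, 1947.

\end{thebibliography}

\appendix

\section{The order of vanishing}\label{app:order}

\begin{proof}[Proof of Lemma~\ref{lem:reduce}]
For a set $M$ of lines, let $U_M$ be the $N\times2|M|$ matrix with the columns $a_e,b_e$ for $e\in M$. Let $U_M[T]$ consist of its rows in $T$.

(1) We have $W(\chi_M)=U_M\,\Omega\,U_M^\top$, where $\Omega$ is block diagonal with invertible $2\times2$ blocks. Since $M$ is a matching, $\Omega\,U_M^\top$ has independent rows. So the rows $T$ of $W(\chi_M)$ have the same rank as $U_M[T]$, and this rank is $|T|$.

(2) The expansion of the minor in $x-\chi_M$ contains a monomial of degree $\mu$. Let $Y$ be the set of lines that occur in this monomial, so that $|Y|\leq\mu$. Let $W'$ be obtained from $W$ by setting $x_e=0$ for all $e\notin M\cup Y$. These values agree with $\chi_M$, so the monomial survives. Hence the rows $T$ of $W'$ are independent.

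Extend $T$ to a row basis $B$ of $W'$. By skew-symmetry $B$ is also a column basis, so the principal submatrix $W'[B,B]$ is nonsingular. Moreover $|B|=\rank W'\geq\rank W(\chi_M)=2|M|$. The standard expansion of the Pfaffian, valid over every field, reads
\[
\Pf W'[B,B]=\sum_{\substack{M'\subseteq M\cup Y\\ 2|M'|=|B|}}\det U_{M'}[B]\prod_{e\in M'}x_e .
\]
So some $M'$ in this sum has $\det U_{M'}[B]\neq0$. This set is a matching, and it covers $B\supseteq T$. Finally $|M'|\geq|M|$ gives $|M\setminus M'|\leq|M'\setminus M|\leq|Y|\leq\mu$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:offline}]
Treat each augmentation as two requests. The first is made by the chosen vertex. The second is made, after the flip, by the other end of the path, and it costs nothing. Before each augmentation the accepted vertices are then exactly the covered ones. So the augmenting paths of our model are the usual augmenting paths, and Theorem~\ref{thm:graph} applies.
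\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:degree}]
Let $\F=\mathbb{Q}$, and give the edges distinct numbers $\gamma_e$. A vertex $u$ of capacity $\beta$ gets its own block of $\beta$ coordinates. An edge $e$ has, for each of its ends $u$, the vector that equals $(1,\gamma_e,\dots,\gamma_e^{\beta-1})$ in the block of $u$ and is zero elsewhere. By the Vandermonde determinant, a set of edges is a matching of lines exactly when it respects all capacities. Let the $i$-th request of $u$ be the $i$-th coordinate of its block. For the same reason, a matching covers the requested coordinates exactly when every degree is at least the demand. Now apply Theorem~\ref{thm:parity}.
\end{proof}

\section{Dead forms}\label{app:dead}

We use the following consequence of unique factorization. If some polynomials have no common factor, and their products with a rational function $g$ are all polynomials, then $g$ is a polynomial.

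\begin{proof}[Proof of Lemma~\ref{lem:det}]
The case $j=0$ is trivial. Let $P$ and $P'$ be the Pl\"ucker vectors of $H$ and $H'$. Choose $u_1,\dots,u_j$ that extend a basis of $H'$ to a basis of $H$, and scale $u_1$ so that
\[
P=u_1\wedge\dots\wedge u_j\wedge P' .
\]
Since the forms $s_i$ vanish on $H'$, contracting $P$ with $s_1,\dots,s_j$ gives $\pm D(s_1,\dots,s_j)\,P'$. Each coordinate of this contraction is a signed sum of products of one coordinate of $P$ and one entry of each $s_i$. So it is a polynomial of degree at most $\deg H+\sum_i\deg s_i$. The coordinates of $P'$ have no common factor, so $D(s_1,\dots,s_j)$ is a polynomial. If the forms are independent on $H$, it is nonzero, and comparing degrees gives
\[
\deg D(s_1,\dots,s_j)+\deg H'\leq\deg H+\sum_i\deg s_i . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:parallel}]
(1) The cut produces $H'=\ker\alpha$, on which all of $L_C$ vanishes. Apply Lemma~\ref{lem:det} with $j=1$. For every $\psi\in L_C$ the value $D(\psi)=p(\psi)\,\alpha(u_1)$ is a polynomial. So $\alpha(u_1)$ is a polynomial, and it is nonzero. Whenever $p(\psi)\neq0$ we get
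\[
\deg p(\psi)\leq\deg D(\psi)\leq\deg H-\deg H' .
\]
Thus the degree drops by at least $\deg p$. The forms of $L_C$ that are dead on $H$ are exactly those in $\ker p$, and all of $L_C$ is dead on $H'$. So $c(H')-c(H)\geq\dim_\F p(L_C)$. Adding the two bounds proves the statement.

(2) Let $Y=\{f\}$, and let $s=s_0+\sum_ex_es_e$ be dead on $H$. Apply the swap to the entries of the row vector $s$. Since $s_f(z)=0$, we get
\[
s^Y(z)=s(z)+(x'_f-x_f)\,s_f(z)=0 .
\]
Swapping again gives $s(z^Y)=0$. As $H$ is the common kernel of its dead forms, $z^Y$ lies in the $\K'$-span of $H$. Extend $\alpha$ linearly to this span. Every $\varphi\in L_C$ is constant, so
\[
p(\varphi)\,\alpha(z^Y)=\varphi(z^Y)=\varphi(z)^Y=p(\varphi)^Y\,\alpha(z)^Y .
\]
Since $\alpha(z)\neq0$, the maps $p$ and $p^Y$ are proportional over $\K'$. The values of each have no common factor, so the ratio lies in $\F$. The values of $p^Y$ do not involve $x_f$, and hence neither do those of $p$.
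\end{proof}

\section{The proof}\label{app:proof}

\begin{proof}[Proof of Lemma~\ref{lem:kappa}]
Choose $t-1$ columns in which the first $t-1$ rows of $A$ form a matrix $R$ with $\det R(\chi)\neq0$. The entries of $A$ and of $R^{-1}$ have nonnegative order.

(1) Clearly $\ord(\lambda A)\geq\ord\lambda$. Conversely, $(\lambda_1,\dots,\lambda_{t-1})$ is obtained from the chosen entries of $\lambda A$ by multiplication with $R^{-1}$.

(2) Let $\tilde\kappa\in\K^t$ be the vector with $\tilde\kappa_t=1$ for which $\tilde\kappa A$ is zero in the chosen columns. By the Schur complement formula, every other entry of $\tilde\kappa A$ is, up to sign, a $t\times t$ minor divided by $\det R$. Hence $\ord(\tilde\kappa A)\geq\mu_t\geq h$. The entries of $\tilde\kappa$ have the denominator $\det R$, so they are power series in $x-\chi$. Let $\kappa$ consist of their terms of degree less than $h$. Then $\kappa_t=1$ and $\ord(\kappa-\tilde\kappa)\geq h$, so $\ord(\kappa A)\geq h$.
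\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:far}]
Both $\lambda A=\val\sigma$ and $\kappa A$ have order at least $r$. So Lemma~\ref{lem:kappa}(1) gives $\ord(\lambda-\kappa)\geq r$. For every far line $g$ it follows that
\[
\kappa A_g=l_g+\sigma_g-(\lambda-\kappa)A_g
\]
has order at least $r-\Delta$.

Let $\bar\kappa$ and $\bar A$ be obtained from $\kappa$ and $A$ by substituting $\chi_g$ for $x_g$, for all far lines $g$. Then $\bar\kappa_t=1$, $\ord(\bar\kappa\bar A)\geq h$, and $\ord(\bar\kappa A_g)\geq r-\Delta$ for all far $g$. Hence
\[
\bar\kappa A=\bar\kappa\bar A+\sum_{g\text{ far}}(x_g-\chi_g)\,\bar\kappa A_g
\]
has order at least $r-\Delta$. Lemma~\ref{lem:kappa}(1) now gives $\ord(\lambda-\bar\kappa)\geq r-\Delta$. Put $\bar l_e=\bar\kappa A_e$. It does not involve the variables of far lines, and $l_e-\bar l_e=(\lambda-\bar\kappa)A_e-\sigma_e$ has order at least $r-\Delta$.
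\end{proof}

\end{document}
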